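# Boundedness of K-semistable Fano varieties with F-regular singularities over a field of positive characteristic

Claude

*Autonomous unpublished manuscript*

**Contents.** 0. Introduction. 1. Saturated filtrations. 2. Bound on the Cartier index. 3. Uniform very ampleness.

# Chapter 0. Introduction

## 0.1. Goal of this paper.

In characteristic zero, the K-semistable Fano varieties of given dimension with volume bounded below form a bounded family [Jia20]. This is the first step in constructing their moduli. Our goal is to prove it in every positive characteristic and every dimension for varieties with strongly F-regular singularities. We also prove it for arbitrary singularities when the index of $K_X$ is prime to $p$. Resolution of singularities is used only for two-dimensional schemes.

Let $k$ be an algebraically closed field of characteristic $p>0$. Let $X$ be a normal projective variety over $k$ of dimension $n$ with $K_X$ $\mathbb Q$-Cartier. We write $A_X(E)$ for the log discrepancy of a prime divisor $E$ over $X$. For an ample $\mathbb Q$-Cartier Weil divisor $L$, set
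$$\alpha(X,L)=\inf\left\{\frac{m\,A_X(E)}{\operatorname{ord}_E D}\ ;\ m>0,\ D\in|mL|,\ \operatorname{ord}_ED>0\right\}.$$
We call $X$ *Fano* if $-K_X$ is ample.

**Theorem A.** *Fix $p$, $n$, $\varepsilon>0$ and an integer $a\ge0$. Let $X$ be a Fano variety of dimension $n$ such that*

1. *$\alpha(X,-K_X)\ge\varepsilon$ and $(-K_X)^n\ge\varepsilon$, and*
2. *at every closed point where $X$ is not strongly F-regular, the Cartier index of $K_X$ is not divisible by $p^{a+1}$.*

*Then $(-K_X)^n\le(n/\varepsilon)^n$, and $-mK_X$ is a very ample Cartier divisor for some $m=m(p,n,\varepsilon,a)$. In particular, these varieties form a bounded family.*

We take the valuative criterion as the definition of K-semistability: for all $E$,
$$A_X(E)\,(-K_X)^n\ge\int_0^\infty\operatorname{vol}(-K_X-tE)\,dt.$$
If $T$ is the pseudo-effective threshold, the integrand is at least $(1-t/T)^n(-K_X)^n$ on $[0,T]$. So K-semistability gives $\alpha(X,-K_X)\ge 1/(n+1)$, as in [FO18].

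**Corollary.** *Fix $p$ and $n$. Consider the K-semistable Fano varieties of dimension $n$ which either have strongly F-regular singularities or have $K_X$ of index prime to $p$. Those of volume at least $\varepsilon$ form a bounded family. In particular, the volumes can accumulate only at $0$.*

Theorem A rests on the following two results.

**Theorem B.** *Let $X$ and $L$ be as in the definition of $\alpha$, with $\alpha=\alpha(X,L)>0$. Write the Cartier index of $L$ at a closed point $x$ as $\ell p^a$ with $p\nmid\ell$. Then*

1. $\ell\cdot\alpha^nL^n\le 2\,n!\exp(n)$, *and*
2. $p^a\cdot\alpha^nL^n\le 3\,n!\,(10(n+1)p)^{n+1}$ *if $X$ is strongly F-regular at $x$.*

**Theorem C.** *Fix $p$, $d$ and $C$. Let $W$ be a normal projective variety of dimension $d$, and $L$ an ample Cartier divisor with $K_W\cdot L^{d-1}\le C$. Assume*

$(\star)$ *there is a smooth point $x$ with $\operatorname{mult}_xD\le Cm$ for all $m$ and all $D\in|mL|$.*

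*Then $L^d\le C^d$, and $mL$ is very ample for some $m=m(p,d,C)$.*

## 0.2. Overview of the proof.

### 0.2.1. The argument in characteristic zero.

Jiang's proof uses Birkar's work on complements [Bir19]. Xu and Zhuang [XZ21] gave another proof, whose two-step outline we keep. They show that the minimizer of the normalized volume is unique, hence invariant under the group of an index one cover. This bounds the Cartier index, and boundedness then follows from [HMX14].

### 0.2.2. Obstacles in positive characteristic.

Both steps use resolution and vanishing theorems. Moreover, when $p$ divides the index, the group of the index one cover is non-reduced, and uniqueness does not imply invariance under such a group.

### 0.2.3. Our approach.

We replace valuations by filtrations that are saturated under Cartier operators. Such filtrations can be specialized and averaged, and at the end they give back divisors.

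For the group $\mu_{p^a}$ we use the surrounding $\mathbb G_m$. We adjoin a variable $s$ of very small weight and average over the action of $1+s$. Strong F-regularity keeps this average from degenerating.

For Theorem C we find a section of bounded degree that annihilates $H^1$. We then induct on the dimension along its zero divisor.

## 0.3. The remaining case.

We do not bound the $p$-part of the index at points that are not strongly F-regular. By Theorem A, this is all that is missing for Jiang's theorem with no hypothesis on the singularities. The integer $m$ in Theorems A and C is not made explicit.

## 0.4. Related work.

In positive characteristic, boundedness of $\varepsilon$-lc del Pezzo surfaces is due to Alexeev [Ale94]. Theorem C is a form of Matsusaka's big theorem [Mat72]; see [Kol85] for low dimensions in arbitrary characteristic. The order of a torsion divisor class is known to be bounded in terms of the F-signature [CR22]. Theorem B assumes no bound on the F-signature.

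The following ideas come from earlier work.

- Midpoints of filtrations and their convexity are from [XZ21] and [BLQ24].
- The description of log discrepancies by Cartier operators is due to Cascini, Mustață and Schwede and to Canton (see [Can17]). The description by logarithmic forms is Temkin's [Tem16].
- Step 1 of Proposition 1.3.2 is the counterpart for Cartier operators of a result on differential operators in [Kaw07, §2.2.3]. Step 2 adapts the proof of [Ber90, Theorem 1.2.1]. The finiteness in Step 4 is Christol's argument [Chr79].
- Gluing and lifting sections after a power of Frobenius is Keel's method [Kee99]. The use of test elements as annihilators of cohomology goes back to Hochster and Huneke.

## 0.5. Outline.

Chapter 1 develops the filtrations. Chapter 2 proves Theorem B. Chapter 3 proves Theorem C and deduces Theorem A.

## 0.6. Preliminaries.

A *local ring* means the local ring of a normal $k$-variety at a closed point, and $\operatorname{ord}$ is the order function of its maximal ideal $\mathfrak m$. Valuations are real and trivial on $k$. We write $q=p^e$.

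An additive map $\phi$ is *$q^{-1}$-linear* if $\phi(a^qb)=a\phi(b)$. It extends to localizations. For a variable $y$, we write $\phi[y]$ for the map $\sum a_jy^j\mapsto\sum\phi(a_{qj})y^j$. We write $\mathcal C^e$ for the iterated Cartier operator on top forms.

A domain is *strongly F-regular* if every nonzero element is sent to $1$ by some $q^{-1}$-linear map. Regular domains have this property. In general it suffices to check it on one element $a$ whose inversion makes the ring regular [HH89].

We also use the following facts.

- **(P1)** In a strongly F-regular F-finite Noetherian local domain, there is $c>0$ such that, for all $q$, an element sent into $\mathfrak m$ by every $q^{-1}$-linear map lies in $\mathfrak m^{\lceil cq\rceil}$ [PT18, §5].
- **(P2)** For a local ring $S$, the multiplicity of $S/gS$ is at most a constant times $\operatorname{ord}g$, for $0\ne g\in\mathfrak m$. This combines Rees's degree formula with Izumi's theorem [Ree61], [Ree89].
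- **(P3)** On any finite set of nonzero rational functions, a valuation can be approximated by rational multiples of divisorial valuations [BJ22, §2].
- **(P4)** If $V$ is normal and projective of dimension $d$ and $L$ is ample Cartier, then $K_V\cdot L^{d-1}\ge-2dL^d$. This is bend and break [Kol96, II.5.8], applied to a general complete intersection curve.
- **(P5)** In characteristic $p$, a finite set-theoretic equivalence relation on an affine scheme of finite type over a field has a geometric quotient. Thus the coordinate ring is finite over the ring of invariants [Kol12, Theorem 6].

# Chapter 1. Saturated filtrations

This chapter sets up the language in which Theorem B is proved. Throughout, $S$ is a local ring.

## 1.1. Definition and first constructions.

**Definition 1.1.1.** A *filtration* on $S$ is a function $\mathcal F:S\to[0,\infty]$ with $\mathcal F(0)=\infty$, $\mathcal F(1)=0$ and
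$$\mathcal F(a+b)\ge\min(\mathcal F(a),\mathcal F(b)),\qquad \mathcal F(ab)\ge\mathcal F(a)+\mathcal F(b).$$
We write $\mathcal F^\lambda$ for the ideal $\{\mathcal F\ge\lambda\}$. We call $\mathcal F$ *$A$-saturated* if
$$q\,\mathcal F(\phi(a))\ge\mathcal F(a)-(q-1)A$$
for all $q$, all $q^{-1}$-linear maps $\phi:S\to S$, and all $a\in S$.

**Lemma 1.1.2.** *Let $d=\dim S$. There is an integer-valued $d$-saturated filtration $\mathcal F_0\ge\operatorname{ord}$ with $\dim_kS/\mathcal F_0^j=\binom{j+d-1}{d}$ for all $j$. It satisfies $\mathcal F_0\le C\operatorname{ord}$ for some $C$.*

*Proof.* Choose a map from a smooth pointed curve $(T,0)$ to the variety, sending $0$ to our point and the generic point to the smooth locus. Let $y$ be a parameter at $0$. Let $P$ be the ideal of the graph in the local ring of the product.

The quotient by the symbolic power $P^{(j)}$ is free over $\mathcal O_{T,0}$ of rank $\binom{j+d-1}{d}$. Define $\mathcal F_0^j$ to be the image of $P^{(j)}$ modulo $y$. This gives a filtration $\mathcal F_0\ge\operatorname{ord}$ with the stated colengths.

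Let $\psi$ be the $q^{-1}$-linear map on $\mathcal O_{T,0}$ with $\psi(1)=1$ and $\psi(y^i)=0$ for $0<i<q$. Then $\phi\otimes\psi$ reduces to $\phi$ modulo $y$. The localization at $P$ is regular of dimension $d$. There $P^j\subset(P^i)^{[q]}$ as soon as $j-d(q-1)>q(i-1)$. For such $i$ and $j$, the map $\phi\otimes\psi$ sends $P^{(j)}$ into $P^{(i)}$. Hence $\mathcal F_0$ is $d$-saturated.

Finally, let $0\neq g\in\mathcal F_0^j$ with $j>0$. Since $\mathcal F_0^{ij}\supset(g^i)+\mathfrak m^{ij}$, we have
$$\binom{ij+d-1}{d}\le i\cdot\dim_k S/((g)+\mathfrak m^{ij}).$$
Letting $i\to\infty$ shows that $S/gS$ has multiplicity at least $j/d$. Now apply (P2). ∎

**Lemma 1.1.3.** *Let $S'=S[y]_{(\mathfrak m,y)}$ and $N>0$. Let $v$ be a valuation centered at $\mathfrak m$, extended by $v(\sum a_jy^j)=\min(v(a_j)+jN)$. Let $\mathcal G\le v$ be an $A$-saturated filtration on $S'$ with $\mathcal G(y)=N$. Then*
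$$\mathcal G^\flat(g)=\sup\{\mathcal G(y^b(g+yG))-bN\ ;\ b\ge0,\ G\in S'\}$$
*is an $A$-saturated filtration on $S$, and $\mathcal G|_S\le\mathcal G^\flat\le v$.*

*Proof.* The expression in braces is at most $v(g)$, and it does not decrease with $b$. So we may compute with a common $b$, which gives the axioms. For saturation, note that $\phi[y]$ maps $y^{qb}(g+yS')$ into $y^b(\phi(g)+yS')$. ∎

**Lemma 1.1.4.** *Suppose that $S=\bigoplus_{j\in\mathbb Z/r}S_j$ is graded, and that multiplication identifies $S_{-j}$ with $\operatorname{Hom}_{S_0}(S_j,S_0)$. Let $\mathcal G$ be $A$-saturated, and assume that the projections satisfy $\mathcal G(\operatorname{pr}_jg)\ge\mathcal G(g)-N$ for some $N\ge0$. Then*

1. *$\mathcal G|_{S_0}$ is $(A+2N)$-saturated, and*
2. *for each $\lambda$, some $j$ satisfies $\dim S_j/(S_j\cap\mathcal G^{\lambda-N})\le\frac1r\dim S/\mathcal G^\lambda$.*

*Proof.* Let $\phi$ be $q^{-1}$-linear on $S_0$, with $q>1$. The rule
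$$\operatorname{pr}_0(b'\tilde\phi(b))=\phi(\operatorname{pr}_0(b'^qb))\qquad(b'\in S)$$
defines a $q^{-1}$-linear map $\tilde\phi$ on $S$. On $S_0$ we have $\phi=\operatorname{pr}_0\circ\tilde\phi$. As $q\le2(q-1)$, this gives (1).

Assertion (2) follows from $\mathcal G^\lambda\subset\bigoplus_j(S_j\cap\mathcal G^{\lambda-N})$. ∎

## 1.2. Averaging.

In this section all filtrations lie between two positive multiples of $\operatorname{ord}$. Let $\lambda_i$ be the jumps of $\mathcal F$, with $\lambda$ repeated $\dim\mathcal F^\lambda/\mathcal F^{>\lambda}$ times. For $\beta>0$, set
$$Z_\beta(\mathcal F)=\sum_i\exp(-\beta\lambda_i)=\beta\int_0^\infty\exp(-\beta\lambda)\dim(S/\mathcal F^\lambda)\,d\lambda .$$
Then $Z_\beta(\mathcal F)\ge1$, and
$$\dim S/\mathcal F^\lambda\le\exp(\beta\lambda)\,Z_\beta(\mathcal F).\tag{1}$$

**Proposition 1.2.1.** *Let $\Gamma$ be a group of $k$-automorphisms of $S$, and let $\mathcal N_-\le\mathcal N_+$ be $\Gamma$-invariant filtrations. Let $\mathcal F$ be an $A$-saturated filtration between them. Then for each $\beta>0$ there is a $\Gamma$-invariant $A$-saturated filtration $\mathcal G$ between them with $Z_\beta(\mathcal G)\le2Z_\beta(\mathcal F)$.*

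*Proof.* Write $Z=Z_\beta$. Let $\mathscr S$ be the set of $A$-saturated filtrations between $\mathcal N_-$ and $\mathcal N_+$. It is stable under $\Gamma$ and under infima.

**Step 1.** *Midpoints.*

For $\mathcal H,\mathcal H'\in\mathscr S$, define their midpoint $\mathcal M$ by
$$\mathcal M^\lambda=\sum_{\mu+\mu'=2\lambda}\mathcal H^\mu\cap\mathcal H'^{\mu'}.$$
Multiplicativity, saturation and the upper bound can be checked on each summand. The summand with $\mu=\mu'$ gives the lower bound. Hence $\mathcal M\in\mathscr S$.

Two filtrations of a finite-dimensional vector space split simultaneously. Applying this modulo high powers of $\mathfrak m$, we can pair the jumps $(\lambda_i,\lambda_i')$ of $\mathcal H$ and $\mathcal H'$ so that $\mathcal M$ has jumps $(\lambda_i+\lambda'_i)/2$ and $\min(\mathcal H,\mathcal H')$ has jumps $\min(\lambda_i,\lambda_i')$.

Put $a_i=\exp(-\beta\lambda_i/2)$ and $b_i=\exp(-\beta\lambda'_i/2)$. If $Z(\mathcal H)=Z(\mathcal H')$, then the Cauchy–Schwarz inequality gives
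$$Z(\min(\mathcal H,\mathcal H'))-Z(\mathcal H)=\tfrac12\sum|a_i-b_i|(a_i+b_i)\le\sqrt{Z(\mathcal H)^2-Z(\mathcal M)^2}.\tag{2}$$

**Step 2.** *Intersecting the translates of a near minimizer.*

Choose $\Lambda$ so that the part $\lambda>\Lambda$ of the integral for $Z(\mathcal N_-)$ is at most $1/2$. Put $u=\dim S/\mathcal N_-^\Lambda$. Choose $\mathcal H\in\mathscr S$ with $Z(\mathcal H)\le Z(\mathcal F)$ and
$$Z(\mathcal H)^2-\inf\nolimits_{\mathscr S}Z^2\le(2u^2)^{-2}.$$
Set $\mathcal G=\inf_{\gamma\in\Gamma}\gamma\mathcal H$.

For $0<\lambda\le\Lambda$, the ideal $\mathcal H^\lambda$ takes at most $u$ values. For each value, $\mathcal G^\lambda$ is the intersection of at most $u$ translates of $\mathcal H^\lambda$. So at most $u^2$ elements $\gamma_i$ serve for all $\lambda\le\Lambda$, and
$$\dim\mathcal H^\lambda/\mathcal G^\lambda\le\sum_i\dim\mathcal H^\lambda/(\mathcal H^\lambda\cap\gamma_i\mathcal H^\lambda).$$
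Integrating and using (2), we obtain $Z(\mathcal G)\le Z(\mathcal H)+\frac12+\frac12\le2Z(\mathcal F)$. ∎

## 1.3. From a filtration to a divisor.

For a separating transcendence basis $t=(t_1,\dots,t_n)$ of a function field, write $dt=dt_1\wedge\dots\wedge dt_n$ and $\omega_t=dt/(t_1\cdots t_n)$.

**Lemma 1.3.1.** *Let $w$ be a valuation with all $w(t_i)\ge0$, whose center $Z\subset\mathbb A^n$ has codimension at least $2$. Then there is a separating basis $t'$ with all $w(t'_i)\ge0$ and $w(dt'/dt)<0$. Its members are quotients of polynomials in $t$ of degree at most $\deg Z$.*

*Proof.* At its generic point, $Z$ is cut out by polynomials of degree at most $\deg Z$, namely the equations of cones over $Z$. Choose two of them, $P_1$ and $P_2$, whose differentials together with those of $n-2$ coordinates form a basis there. We may assume $w(P_2)\ge w(P_1)$.

Let $t'$ consist of $P_1$, $P_2/P_1$ and these coordinates. Then $w(dt'/dt)=-w(P_1)<0$. ∎

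**Proposition 1.3.2.** *Let $R=\mathcal O_{X,x}$, with $X$ as in 0.1. Let $\mathcal G$ be an $A$-saturated filtration on $R$, with $A\geq 0$, which is positive on $\mathfrak m$ and bounded above by a valuation. If $g\neq0$ and $\mathcal G(g)\ge\lambda>0$, then*
$$\inf_E\frac{A_X(E)}{\operatorname{ord}_Eg}\le\frac A\lambda,$$
*where $E$ runs over the prime divisors over $X$ with center $x$.*

*Proof.* Let $K$ be the function field of $X$.

**Step 1.** *The radical $\bar{\mathcal G}(a)=\lim\mathcal G(a^j)/j$ is $A$-saturated.*

It is a filtration, because $(a+b)^q=a^q+b^q$. It is finite on nonzero elements. It is also *homogeneous*, that is, $\bar{\mathcal G}(a^j)=j\bar{\mathcal G}(a)$.

Fix $a$, $\phi$ and $\mu<\bar{\mathcal G}(a)$. Put $H(b)=\inf_{j\ge0}(\mathcal G(ba^j)-j\mu)$. Then $H\le\mathcal G$ and $H(1)>-\infty$. From $b\phi(a)a^j=\phi(b^qa^{qj+1})$ we get
$$H(b\phi(a))\ge H(b)+\frac{\mu-(q-1)A}{q}.$$
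Applying this to the powers of $\phi(a)$ gives $q\,\bar{\mathcal G}(\phi(a))\ge\mu-(q-1)A$.

**Step 2.** *There is an $A$-saturated valuation $w\ge\mathcal G$.*

Choose $h\ne0$ with $R_h$ regular. By Zorn's lemma, there is a maximal homogeneous $A$-saturated filtration $w\ge\bar{\mathcal G}$ with $w(h)=\bar{\mathcal G}(h)$.

If $w(f)<\infty$, put $w_f(a)=\lim_j(w(af^j)-jw(f))$. This is a homogeneous filtration with $w_f\ge w$. It is $A$-saturated, because $\phi(a)f^j=\phi(af^{qj})$.

Maximality first gives $w_h=w$, so $w(ah)=w(a)+w(h)$ for all $a$. Therefore $w_f(h)=w(h)$ for every $f$, and maximality gives $w_f=w$. So $w$ is multiplicative.

The ideal $\{w=\infty\}$ is stable under every $\phi$ and contains no power of $h$. Since $R_h$ is strongly F-regular, this ideal is zero. Thus $w$ is a valuation on $K$. The saturation inequality extends to $K$ through $\phi(b/c^q)=\phi(b)/c$.

**Step 3.** *Logarithmic forms.*

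Let $\eta$ generate $\mathcal O(rK_X)$ at $x$, and put $J(t)=\frac1rw(\eta/\omega_t^r)$. We claim $J(t)\le A$ for every separating basis $t$.

Fix nonzero local sections $\sigma_i$ of $\mathcal O(-iK_X)$ for $0\le i<r$. Write $q-1=jr+i$ and $\sigma=\eta^{-j}\sigma_i$. The map $\phi(a)=\mathcal C^e(a\sigma\omega^q)/\omega$ does not depend on the top form $\omega$. It preserves $R$, as one checks in codimension one.

Since $\mathcal C\omega_t=\omega_t$, the map $\phi$ sends $a=\omega_t^{1-q}/\sigma$ to $1$. Hence
$$(q-1)A\ge w(a)=(q-1)J(t)+O(1),$$
and the claim follows.

Fix a small $\epsilon>0$, and choose $t$ with $J(t)>\sup J-\epsilon$. Put $\theta_i=t_i\partial/\partial t_i$. Replacing $t_i$ by $a$ multiplies $\omega_t$ by $\theta_ia/a$. So $w(\theta_ia)\ge w(a)-\epsilon$ for all $a\in K$.

Write $a=\sum_{I\in[0,q)^n}a_{I,q}^q\,t^I$. For $q=p$, each term is obtained from $a$ by applying a polynomial of degree $n(p-1)$ in the $\theta_i$. Iterating, we get for all $q$
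$$w(a_{I,q}^q\,t^I)\ge w(a)-n(q-1)\epsilon.\tag{3}$$

**Step 4.** *Passing to a discrete valuation.*

Choose a finite set $\mathcal A\subset K^\times$ containing $g$, the function $\eta/\omega_t^r$, and elements of $\mathfrak m$ that generate an affine coordinate ring at $x$.

We have $a_{I,q}\,\omega_t=\mathcal C^e(at^{-I}\omega_t)$. Along each prime divisor of $X$, the Cartier operator satisfies $\operatorname{ord}(\mathcal C^e\xi)+1\ge(\operatorname{ord}\xi+1)/q$. So the $a_{I,q}$, for all $a\in\mathcal A$, $I$ and $q$, have poles bounded by one divisor. They therefore span a finite-dimensional space. Take a basis of this space adapted to $w$.

By (P3), there is a discrete $\mathbb Q$-valued valuation $w_0$ which is within $\epsilon$ of $w$ on this basis, on $\mathcal A$ and on the $t_i$. By (3),
$$w_0(a_{I,q}^qt^I)\ge w(a)-(2n+1)q\epsilon\qquad(a\in\mathcal A).$$

Let $\tau:K\to K[[T_1,\dots,T_n]]$, $\tau(a)=\sum\tau_U(a)T^U$, be the Taylor homomorphism with $\tau(t_i)=t_i(1+T_i)$. When all $U_i<q$, we have $\tau_U(a)=\sum_I\binom IUa_{I,q}^qt^I$. Taking the least such $q$ gives
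$$w_0(\tau_U(a))\ge w(a)-(2n+1)p\epsilon|U|\qquad(a\in\mathcal A,\ U\ne0).$$
Choose a rational $\delta$ with $(2n+2)p\epsilon<\delta<(2n+3)p\epsilon$, and set
$$w'(a)=\min_U\big(w_0(\tau_U(a))+\delta|U|\big)\qquad(a\in k[\mathcal A]).$$
This is a Gauss valuation of convergent series, so it defines a discrete valuation on $K$. It agrees with $w_0$ on $\mathcal A$. Hence it is centered at $x$, and $w'(g)\ge\lambda-\epsilon$.

Since $\tau(\theta_ia)=(1+T_i)\,\partial\tau(a)/\partial T_i$, we have $w'(\theta_ia)\ge w'(a)-\delta$ on $k[\mathcal A]$, and hence on $K$. Taking determinants gives
$$w'(\omega_{t'}/\omega_t)\ge-n\delta\quad\text{for every separating basis }t'.\tag{4}$$

**Step 5.** *Conclusion.*

By (4), $w'(dt'/\omega_t)$ is bounded below as $t'$ runs over the separating bases in the valuation ring. So it attains a minimum. By Lemma 1.3.1, the residue field of $w'$ then has transcendence degree $n-1$. Thus $w'=c\operatorname{ord}_E$ for a prime divisor $E$ over $X$.

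Choose $t'$ so that $\omega_{t'}$ has a simple pole along $E$. Then
$$cA_X(E)=\tfrac1rw'(\eta/\omega_{t'}^r)\le J(t)+\epsilon+n\delta\le A+\epsilon+n\delta .$$
Letting $\epsilon\to0$ proves Proposition 1.3.2. ∎

# Chapter 2. Bound on the Cartier index

In this chapter we prove Theorem B.

## 2.1. Setting.

The number $\alpha^nL^n$ does not change when $L$ is replaced by a multiple. So we may assume that the index $r$ of $L$ at $x$ is either prime to $p$ or a power of $p$. Put $R=\mathcal O_{X,x}$ and
$$\tilde R=\bigoplus_{j\in\mathbb Z}R(jL).$$
This is a normal domain. Let $f$ be a unit of degree $r$, and put $t=f-1$. Let $\mathfrak n$ be the maximal graded ideal, so that $\tilde R/\mathfrak n=k[f^{\pm1}]$.

If $g\in H^0(X,mL)$ defines $D$, then $g^r/f^m\in R$ is a local equation of $rD$. Recall also that $h^0(mL)\sim m^nL^n/n!$.

## 2.2. Index prime to $p$.

*Proof of Theorem B (1).* The index one cover $S=\tilde R/(t)=\bigoplus_{j\in\mathbb Z/r}S_j$ is a normal local ring of dimension $n$, with $S_0=R$. The filtration of Lemma 1.1.2 has $Z_\beta(\mathcal F_0)=(1-\exp(-\beta))^{-n}$.

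Let $M$ be large. Apply Proposition 1.2.1 with $\Gamma=\mu_r(k)$, $\mathcal N_-=\operatorname{ord}$, $\mathcal N_+=C\operatorname{ord}$ and $\beta=n/M$. We obtain an $n$-saturated filtration $\mathcal G$ by graded ideals. By (1) and Lemma 1.1.4 with $N=0$, some $j$ satisfies
$$\dim S_j/(S_j\cap\mathcal G^M)\le(2+o(1))\,\frac{\exp(n)}{r}\left(\frac Mn\right)^n.$$

Let $m\equiv j\pmod r$ be the least positive integer for which $h^0(mL)$ exceeds this bound. Then some nonzero $g\in H^0(mL)$ has $\mathcal G(g)\ge M$. Proposition 1.3.2, applied to $\mathcal G|_R$ and $g^r/f^m$, gives $\alpha\le nm/M$. Letting $M\to\infty$ yields $r\alpha^nL^n\le2\,n!\exp(n)$. ∎

## 2.3. Index a power of $p$.

*Proof of Theorem B (2).* Put
$$B=\tilde R_{(\mathfrak n,t)}=\bigoplus_{j\in\mathbb Z/r}B_j,\qquad B_0=R[t]_{(\mathfrak m,t)},\qquad N=(n+1)p,\qquad \rho=N/r.$$
Let $\mathcal F_0$ be the $(n+1)$-saturated filtration on $B$ given by Lemma 1.1.2.

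**Step 1.** *There is $c\in(0,1]$ such that $\mathcal F_0^{(n+1)q}\subset t^qB+\mathfrak n^{\lceil cq\rceil}B$ for all $q$.*

A $q^{-1}$-linear map on $R$ sends $R(qjL)$ into $R(jL)$. So it extends to $\tilde R$, by zero in the degrees not divisible by $q$. If $R_a$ is regular, so is $\tilde R_a$. Hence $\tilde R$ is strongly F-regular.

Let $I_q\subset\tilde R$ be the ideal of elements sent into $\mathfrak n$ by all $q^{-1}$-linear maps. The powers of $\mathfrak n$ are primary, because their associated primes are graded. So (P1) for $\tilde R_{\mathfrak n}$ gives $I_q\subset\mathfrak n^{\lceil cq\rceil}$.

Let $g\in\tilde R$ satisfy $\mathcal F_0(g)\ge(n+1)q$. By saturation, $\phi(g)\in(\mathfrak n,t)$ for every $q^{-1}$-linear $\phi$. This condition depends only on $g$ modulo $t^q=f^q-1$. So we may assume $g=\sum_{0\le j<rq}g_j$, with $g_j$ of degree $j$.

Suppose some $g_j\notin I_q$. Then a homogeneous $\phi$ sends $g_j$ to $1$. For $i\neq j$, the element $\phi(g_i)$ is zero or has degree $(i-j)/q$. This degree is not divisible by $r$, so $\phi(g_i)\in\mathfrak n$. Thus $\phi(g)\equiv1\pmod{\mathfrak n}$, a contradiction. Hence $g\in I_q$.

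**Step 2.** *Averaging over $1+s$.*

Let $B'=B[s]_{(\mathfrak n,t,s)}$. Let $\gamma$ be the automorphism of $B'$ which fixes $s$ and multiplies $R(jL)$ by $(1+s)^j$. Let $\Gamma$ be generated by $\gamma$ and the scalings of $s$ by $k^\times$. Then
$$\gamma(\mathfrak nB')=\mathfrak nB',\qquad\gamma(t)=t+s^rf.$$

Let $\mathcal N_-$ be the filtration generated by giving $(\mathfrak n,t,s)$ the weights $(1,N,\rho)$. Let $\mathcal N_+$ be the one with weights $(N/c,N,\rho)$. Since $r\rho=N$, both are $\Gamma$-invariant.

We have $\mathcal F_0\le\mathcal N_+$ on $B$. At levels $\lambda<n+1$ this is clear. At other levels, apply Step 1 with $(n+1)q\le\lambda<Nq$. Therefore
$$\mathcal F^\lambda=\sum_{a,b\geq 0}s^at^b\,\mathcal F_0^{\lambda-a\rho-bN}B'$$
defines a filtration between $\mathcal N_-$ and $\mathcal N_+$.

The filtration $\mathcal F$ is $(n+1+N+\rho)$-saturated, and hence $3N$-saturated. Indeed, $q$-th powers of $s$ and $t$ factor out of any $q^{-1}$-linear $\phi$ on $B'$. For $a,b<q$, the map $g\mapsto\phi(s^at^bg)$ on $B$ is a $B'$-linear combination of $q^{-1}$-linear maps $B\to B$.

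Take $M$ large and $\beta=1/M$. Then $Z_\beta(\mathcal F)\le(1+o(1))M^{n+2}/\rho$. Proposition 1.2.1 and (1) give a $\Gamma$-invariant $3N$-saturated filtration $\mathcal G$ between $\mathcal N_-$ and $\mathcal N_+$ with
$$\dim B'/\mathcal G^{2M}\le15M^{n+2}/\rho.\tag{5}$$

**Step 3.** *Elimination of $s$.*

Let $v$ be a valuation centered at $x$ with $v(\mathfrak m)\ge rN/c$. Extend it to $R[t]$ with weight $N$ on $t$, then to $B$, and then to $B[s]$ with weight $\rho$ on $s$. The $r$-th power of a homogeneous element of $\mathfrak n$ lies in $\mathfrak m\tilde R$. Hence $\mathcal G\le\mathcal N_+\le v$. Lemma 1.1.3 now gives a $3N$-saturated filtration $\mathcal G_1=\mathcal G^\flat\le v$ on $B$.

Being invariant under the scalings, $\mathcal G$ is homogeneous in $s$. Hence $\mathcal G_1(g)=\sup_a(\mathcal G(s^ag)-a\rho)$. For each $a\le M/\rho$, the ideal $\{g\in B\,;\,s^ag\in\mathcal G^{2M}\}$ is contained in $\mathcal G_1^M$. So (5) gives
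$$\dim B/\mathcal G_1^M\le15M^{n+1}.\tag{6}$$

Write $\gamma(g)=\sum_is^i\vartheta_i(g)$ for $g\in B$. Invariance and homogeneity give $\mathcal G_1(\vartheta_ig)\ge\mathcal G_1(g)-i\rho$. For $i<r$, the operator $\vartheta_i$ acts on $B_j$ as multiplication by $\binom ji$. So each $\operatorname{pr}_j$ is a linear combination of $\vartheta_0,\dots,\vartheta_{r-1}$, and
$$\mathcal G_1(\operatorname{pr}_jg)\ge\mathcal G_1(g)-N.$$
The loss $N$ does not depend on $r$.

**Step 4.** *Counting sections and elimination of $t$.*

By Lemma 1.1.4 and (6), $\mathcal G_1|_{B_0}$ is $5N$-saturated, and some $j$ satisfies
$$\dim B_j/(B_j\cap\mathcal G_1^{M-N})\le15M^{n+1}/r.$$
Let $m\equiv j\pmod r$ be the least positive integer with $h^0(mL)>30NM^n/r$. Then the subspace $\bigoplus_{0\le b\le M/2N}t^bH^0(mL)$ of $B_j$ contains an element $G\ne0$ with $\mathcal G_1(G)\ge M-N$.

Let $t^bg$ be the lowest term of $G$. Then $G^r/f^m\in R[t]$ has lowest term $t^{rb}g^r/f^m$. Lemma 1.1.3, applied to $\mathcal G_1|_{B_0}$, gives a $5N$-saturated filtration $\mathcal G_2\le v$ on $R$. It is positive on $\mathfrak m$, and
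$$\mathcal G_2(g^r/f^m)\ge r(M-N)-rbN\ge r(M/2-N).$$
By Proposition 1.3.2, $\alpha\le5Nm/(M/2-N)$. Letting $M\to\infty$ yields $r\alpha^nL^n\le3\,n!\,(10N)^{n+1}$. Theorem B is proved. ∎

# Chapter 3. Uniform very ampleness

In this chapter we prove Theorem C by induction on $d$, and then deduce Theorem A.

Here *bounded* means bounded in terms of $p$, $d$ and $C$. We write $K=K_W$ and $\deg Z=L^{\dim Z}\cdot Z$. Every subvariety has degree at least $1$. Counting conditions at $x$ shows that $(\star)$ implies $L^d\le C^d$. For $d=1$ the genus and the degree are bounded, and the theorem is clear. So assume $d\ge2$.

## 3.1. Intersection numbers of Weil divisors.

Let $G$ be a reduced divisor with normalization $G^\nu$. By resolution in dimension two [Lip78], there is a normal projective birational model $\pi:Y\to W$ such that $Y$ and the strict transform $\tilde G$ are regular over the complement of a subset of codimension at least $3$. We work over this complement, and use Mumford's numerical pullback at the points of codimension two.

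For Weil divisors $B$ and $B'$, put $B\cdot B'=\pi^*B\cdot\pi^*B'\cdot L^{d-2}$. This is computed over a general complete intersection surface. The Hodge index theorem gives $B^2\le(\deg B)^2$.

**Lemma 3.1.1.** *Let $D=\sum a_jG_j$ be an effective Weil divisor with $\deg D$ and $K\cdot D$ bounded above. Then $|G_j^2|$, $\deg K_{G_j^\nu}$, and the degree of the conductor divisor on $(D_{\rm red})^\nu$ are bounded.*

*Proof.* For a reduced divisor $G$, write $\pi^*(K+G)=K_Y+\tilde G+\Theta$. Adjunction gives
$$(K+G)\cdot G=\deg K_{G^\nu}+\delta(G),\qquad\delta(G)=\deg\Theta|_{\tilde G}.$$

At a point of codimension two, $-\lfloor\Theta\rfloor-\tilde G$ is $\pi$-numerically equivalent to $K_Y+\{\Theta\}$. So $R^1\pi_*\mathcal O(-\lfloor\Theta\rfloor-\tilde G)=0$ there, by the vanishing theorem for birational morphisms of excellent surfaces [Kol13, Theorem 10.4]. Thus the ideal $\pi_*\mathcal O(-\lfloor\Theta\rfloor)\subset\mathcal O_W$ maps onto $\mathcal O_{\tilde G}(-\lfloor\Theta\rfloor)$. It follows that $\delta(G)$ is at least the degree of the conductor, and in particular $\delta(G)\ge0$.

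Now
$$K\cdot D=\sum_ja_j\big(\deg K_{G_j^\nu}+\delta(G_j)-G_j^2\big),$$
and $\sum a_j\le\deg D$. Each of the three terms in parentheses is bounded below, by (P4), the above, and the Hodge index theorem. So each is bounded, and so is $K\cdot G_j$. For $G=D_{\rm red}$ this bounds $(K+G)\cdot G$ from above, and hence bounds $\delta(G)$. ∎

## 3.2. A section that annihilates cohomology.

Choose coordinates at the point $x$ of $(\star)$. For a section $s$, let $\nu(s)$ be the exponent of its lowest monomial in the graded lexicographic order. Let $\Delta$ be the corresponding Newton–Okounkov body of $L$. It has volume $L^d/d!$. For a compact $Q\subset\operatorname{int}\Delta$ and $j\gg0$, every lattice point of $jQ$ lies in $\nu(H^0(jL))$ [KK12].

By $(\star)$, the diameter of $\Delta$ is bounded. So $\Delta$ contains a ball whose radius is bounded away from $0$.

**Lemma 3.2.1.** *Let $B$ be a Weil divisor with $0\ne b\in H^0(NB)$. Let $c$ be a nonzero section of a multiple of $L$. For $m>0$ and each lattice point $u$ in the interior of $\nu(b)/N+m\Delta$, there is a section $\mathcal C^e(cs)\in H^0(K+B+mL)$ of value $u-(1,\dots,1)$.*

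*Proof.* Fix nonzero $s_j\in H^0(K+jB+m_*L)$ for $0\le j<N$, with $m_*$ large. Write $q=Ni+j$. We look for a section $s'$ of a multiple of $L$ with
$$cb^is_js'\in H^0(K+q(B+mL)),\qquad\nu(cb^is_js')=qu-(1,\dots,1).$$
It must have degree $qm+O(1)$ and value $q(u-\nu(b)/N)+O(1)$. So it exists for $q\gg0$.

The operator $\mathcal C^e$ sends $z^{qI}\omega_z$ to $z^I\omega_z$ and kills the other monomial forms. It therefore preserves the order of the surviving terms, and the lemma follows. ∎

**Lemma 3.2.2.** *The divisor $m'L-K$ is big for some bounded $m'$.*

*Proof.* By Lemma 3.2.1 with $B=0$, there is $D\in|K+m_1L|$ with $m_1$ bounded. We have $K\cdot D\le D^2\le(\deg D)^2$. By Lemma 3.1.1, every component $G$ of $D$ has $|G^2|$ bounded.

For $0\le j\le i$, the sections of $iL-jG$ modulo those of $iL-(j+1)G$ define a linear system on $G^\nu$. Its mobile part $H$, taken on a model where it is free, satisfies
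$$H\cdot L^{d-2}\le(iL-jG)\cdot G\le C_1i$$
with $C_1$ bounded. If the image of the system has dimension $a$, its degree is at most $H^aL^{d-1-a}\le(C_1i)^a$, by the Khovanskii–Teissier inequalities. So the system has at most $(C_1i)^{d-1}+d$ independent sections.

Summing over $j<\tau i$, we see that $L-\tau G$ is big for some $\tau$ bounded away from $0$. Adding over the components of $D$ proves the lemma. ∎

**Proposition 3.2.3.** *For some bounded $m_0$, the system $|m_0L|$ is birational, and there is $0\neq h\in H^0(m_0L)$ with the following property. Every closed subset of codimension at least $3$ is contained in another one, with complement $U$, such that $h$ annihilates $H^1(U,jL)$ for all $j\in\mathbb Z$.*

*Proof.* Take a finite map $\varpi:W\to\mathbb P^d$ with $\varpi^*\mathcal O(1)=\mathcal O(N'L)$. There is a form $c\ne0$ such that multiplication by $c$ on $\bigoplus_{0\le i<N'}\varpi_*\mathcal O(iL)$ factors through a sum of line bundles. Line bundles have no $H^1$ on an open set $U'\subset\mathbb P^d$ whose complement has codimension at least $3$. So $c$ annihilates every $H^1(\varpi^{-1}U',jL)$. The degree of $c$ is not controlled.

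Apply Lemma 3.2.1 with this $c$, with $B=m'L-K$, and with $m$ bounded but large. Put $m_0=m+m'$. We obtain $0\ne h=\mathcal C^e(cs)\in H^0(m_0L)$. For $\xi\in H^1(\varpi^{-1}U',jL)$ with Frobenius image $F^e\xi$, we have
$$h\xi=\mathcal C^e(s\,c\,F^e\xi)=0.$$

For a suitable bounded $m$, the differences of the lattice points $u$ in Lemma 3.2.1 generate $\mathbb Z^d$, and their convex hull has volume greater than $\frac12m_0^dL^d/d!$. So the image of $|m_0L|$ has dimension $d$ and degree greater than $\frac12(m_0L)^d$. Hence the map has degree one. ∎

From now on, $D=\operatorname{div}h$ and $V=(D_{\rm red})^\nu$. Since $K\cdot D=m_0\deg K$, Lemma 3.1.1 applies to $D$.

## 3.3. The inductive hypothesis on $V$.

**Lemma 3.3.1.** *A bounded multiple of $L|_V$ is very ample.*

*Proof.* Let $G$ be a component of $D$. By Lemma 3.1.1 and induction, it suffices to prove $(\star)$ for $G^\nu$ with a bounded constant.

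**Step 1.** *A degree estimate.*

Let $t_i=s_i/s_0$ be a separating basis which is regular at the generic point of $G$, where $s_i\in H^0(mL)$ and $m$ is bounded. Such a basis exists because $|m_0L|$ is birational. Multiplying by $h$, we may assume that all $s_i$ vanish on $G$.

On the normalized blowup of their base ideal, write $mL=H+F$ with $H$ free and $F\ge\tilde G$. Then for $0\le a\le d-1$,
$$\tilde G\cdot H^a(mL)^{d-1-a}\le F\cdot H^a(mL)^{d-1-a}\le(mL)^d.\tag{7}$$
In particular, the image of $G$ in $\mathbb A^d$ has bounded degree.

**Step 2.** *We may assume that this image has dimension $d-1$.*

The form $s_0^{d+1}dt$ is a section of $K+(d+1)mL$. So $\operatorname{ord}_G(dt)$ is a bounded nonnegative integer. If the image of $G$ has codimension at least $2$, Lemma 1.3.1 lowers this integer, and by Step 1 the new basis again has bounded $m$. This can happen only a bounded number of times.

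**Step 3.** *Verification of $(\star)$.*

Let $y\in\tilde G$ be general, and let $D'\in|jL|_{G^\nu}|$. The map given by $H$ is finite over the image of $y$. So $d-2$ general members of its system through $y$ meet the pullback of $D'$ properly. Therefore $\operatorname{mult}_yD'\le j\,L\cdot H^{d-2}\cdot\tilde G$, and (7) gives $(\star)$. ∎

## 3.4. Gluing.

**Lemma 3.4.1.** *For some bounded $m$, there are sections of $mL|_V$ without common zeros, each of which descends to $D_{\rm red}$ outside a subset of codimension at least $3$ in $W$.*

*Proof.* By Lemma 3.3.1, a bounded multiple $L'$ of $L$ embeds $V$ with bounded degree in a projective space of bounded dimension. Let $\hat V$ be the affine cone. Let $\kappa$ be the natural map from $\hat V\setminus\{0\}$ to the total space of $\mathcal O_W(-L')$.

**Step 1.** *The gluing relation.*

Consider the $(d-2)$-dimensional subvarieties $\Sigma\subset V\times_WV$ that lie over the singular locus of $D_{\rm red}$. Their total degree is at most the square of the degree of the conductor, so it is bounded.

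Let $\mathcal E_1\subset\hat V\times\hat V$ be the union of the diagonal and the cones $\{\kappa(v)=\kappa(v')\}$ over these $\Sigma$. It is reflexive, symmetric, finite over both factors, and of bounded degree.

We claim that, for some bounded $j$, the forms $\varphi$ of degree $j$ with $\varphi(v)=\varphi(v')$ on $\mathcal E_1$ have no common zero on $V$.

**Step 2.** *Proof of the claim.*

Suppose not. Take a sequence of examples in which the least such $j$ tends to infinity, infinite values being allowed. Pass to the ultraproduct $k^*$ of the base fields, which is algebraically closed of characteristic $p$. Since degrees are bounded, we obtain $\hat V$ and $\mathcal E_1$ over $k^*$. Components, dimensions, degrees and inclusions transfer between $k^*$ and almost all members of the sequence [DS84].

Over $k^*$, let $\mathcal E_i$ be the $i$-fold composite of $\mathcal E_1$. Let $\mathcal E_i'$ be the union of its components not contained in $\mathcal E_{i-1}$. By symmetry, the two projections of $\mathcal E_i'$ have the same image $P_i$. Since $\mathcal E_{i+1}=\mathcal E_i\cup(\mathcal E_i'\circ\mathcal E_1)$, the closed sets $P_i$ decrease. So they stabilize, say at $P$.

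Suppose $P\neq\emptyset$. Then there are components $P'$ and $P''$ of $P$ of maximal dimension, and infinitely many distinct components of the $\mathcal E_i$ that map finitely onto both. Choose more than $\deg P''$ of them and transfer to the sequence. We find that the general fiber of $\kappa$ on $P''$ has more than $\deg P''$ points. This contradicts the projection formula, because the image in $W$ has $L'$-degree at least $1$.

Hence the $\mathcal E_i$ stabilize to a finite equivalence relation. By (P5), $k^*[\hat V]$ is finite over the ring of invariants, which is graded. So finitely many invariant forms of one degree have no common zero on $V$. They transfer to the sequence, a contradiction.

**Step 3.** *Descent in codimension one.*

Let $O$ be the local ring of $D_{\rm red}$ at a singular point of codimension one. Let $O'$ be its normalization, with Jacobson radical $\mathfrak r$. By Lemma 3.1.1, there is a bounded $u$ such that $\mathfrak r^u\subset O$ and $O'/\mathfrak r$ has dimension at most $u$ over the residue field $k_O$ of $O$.

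Trivialize $L$ at this point, and let $\varphi$ be as in the claim. Then $\varphi\otimes1-1\otimes\varphi$ is nilpotent in $(O'/\mathfrak r)\otimes_{k_O}(O'/\mathfrak r)$. So for $q\ge u^2$ we have $\varphi^q\in O+\mathfrak r$, and hence $\varphi^{q^2}\in O$. ∎

## 3.5. Proofs of the main statements.

*Proof of Theorem C.* Take a section as in Lemma 3.4.1. By Proposition 3.2.3, we may assume that it is defined on $D_{\rm red}\cap U$, where $h$ annihilates every $H^1(U,jL)$.

The multiplicities of $D$ are bounded. So for a bounded $q$, the $q$-th powers of local lifts glue to a section $\sigma$ on the scheme $D\cap U$. Let $\sigma_i$ be local lifts of $\sigma$, and write $\sigma_i-\sigma_j=h\xi_{ij}$. Then
$$\sigma_i^p-\sigma_j^p=h\cdot h^{p-1}\xi_{ij}^p,$$
and the cocycle $h^{p-1}\xi_{ij}^p$ is a coboundary. Hence $\sigma^p$ lifts to $U$, and by normality to $W$.

These lifts have no common zero on $D$. Together with $h$, they show that a bounded multiple of $L$ is base point free, and we may take it to be birational as well.

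So $W$ is the normalization of a projective variety of bounded degree. Such varieties are parametrized by a scheme of finite type over $\mathbb F_p$. Normalize its geometric generic fibers and spread out. Noetherian induction then shows that a bounded multiple of $L$ is very ample. ∎

*Proof of Theorem A.* By Theorem B and hypothesis (2), the local indices of $K_X$ are bounded in terms of $p,n,\varepsilon,a$. So $L=-rK_X$ is Cartier for some $r=r(p,n,\varepsilon,a)$.

The exceptional divisor of the blowup of a smooth point $x$ has log discrepancy $n$. Hence $\operatorname{mult}_xD\le(nr/\varepsilon)\,m$ for every $D\in|mL|$. Also $K_X\cdot L^{n-1}<0$. Theorem C with $C=nr/\varepsilon$ gives both assertions. ∎
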